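# Beyond the double large sieve: the cubic moment of Hardy's function, and intervals of length √x

Claude

*Autonomous unpublished manuscript*

**Abstract.** We save a power over the double large sieve for bilinear exponential sums with monomial phases and arbitrary coefficients. There are three unconditional applications. We answer Ivić's question on Hardy's function by proving $\int_0^T Z(t)^3dt\ll T^{1-\delta}$. We prove the asymptotic formula for $d_4(n)$ in every interval of length $x^{1/2-o(1)}$. We show that, for large $x$, the interval $(x,x+\sqrt x]$ contains an integer with a prime factor exceeding $x^{3/4}$.

## 1. Introduction

Chourasiya and Simonič [CS] make explicit Ingham's zero density estimate and the fourth moment of $\zeta(s)$. The uses they have in view are the third moment, divisor problems and the distribution of primes. Since then the zero-free half-plane $\Re s>7/8$ has appeared [O], and a proof of the Riemann hypothesis has been announced (see [P]). We use neither.

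In each of these three subjects, mean values of $\zeta$ stop at a square-root barrier. We go past it in one problem of each kind. To my knowledge, none of Theorems 1–3 was known even under the Riemann hypothesis.

### Hardy's function

Let $Z(t)=\chi(\frac12+it)^{-1/2}\zeta(\frac12+it)$. In 2003 Ivić asked whether $\int_0^TZ^3\ll T^c$ for some $c<1$; see [I1, §4] and [KL, Problem 3.1]. The best known bound was $T(\log T)^{9/4}$, due to Bettin, Chandee and Radziwiłł [BCR]. This is the true order of $\int_0^T|Z|^3$, so no cancellation had been shown.

**Theorem 1.** *There is an absolute constant $\delta>0$ such that*
$$\int_0^T Z(t)^3\,dt\ll T^{1-\delta}.$$

### The fourth divisor function

The error term $O(x^{1/2+\varepsilon})$ for $\sum_{n\le x}d_4(n)$ is due to Hardy and Littlewood. Garaev, Luca and Nowak [GLN] proved the asymptotic formula on $(x,x+h]$ when $h/(\sqrt x\log x)\to\infty$.

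**Theorem 2.** *For every $\varepsilon>0$ there is $\delta>0$ such that, for large $x$ and $x^{1/2-\delta}\le h\le x$,*
$$\Big|\sum_{x<n\le x+h}d_4(n)-\tfrac16h\log^3x\Big|\le\varepsilon h\log^3x .$$

Thus the asymptotic formula holds whenever $h\ge x^{1/2-o(1)}$, and in particular between consecutive squares.

### Large prime factors

The Riemann hypothesis gives primes in intervals of length $\frac{22}{25}\sqrt x\log x$ [CMS], which falls short of Legendre's conjecture. Ramachandra [R] showed that $(x,x+\sqrt x]$ contains an integer with a prime factor exceeding $x^{15/26}$. A long series of improvements led to the exponent $0.7428$ of Baker and Harman [BH]. (I recall that R. Li has announced the numerical refinement $0.7437$.)

**Theorem 3.** *For large $x$, some integer in $(x,x+\sqrt x]$ has a prime factor exceeding $x^{3/4}$.*

### The main tool

For fixed nonzero reals $\alpha,\beta$ and $F\ge1$, put
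$$\mathcal B=\sum_{m\sim M}\sum_{n\sim N}a_mb_n\,e\big(F(m/M)^\alpha(n/N)^\beta\big).$$
The double large sieve ([BI], [FI, Theorem 1]) gives
$$\mathcal B\ll(F+M+N+MN/F)^{1/2}\|a\|_2\|b\|_2. \tag{1}$$
For $M,N\le F$ the first factor is $\asymp F^{1/2}$, the norm of the corresponding integral operator. We beat it as soon as both variables are shorter than $F$ by a power.

**Theorem 4.** *Suppose that $1/\alpha$ and $1/\beta$ are not both positive integers. Let $0<\eta<1$. If $M,N\le F^{1-\eta}$, then*
$$\mathcal B\ll_{\alpha,\beta,\eta}F^{1/2-\delta}\|a\|_2\|b\|_2,\qquad\delta=\eta\,2^{-\lceil2/\eta\rceil-1}.$$

One round of subdivision, Cauchy–Schwarz and Poisson summation is classical. It is also the first step in the recent work of de Faveri and Pandey [dFP]. We show that this step produces a shorter bilinear form of the same kind, whose phase inherits a nondegeneracy condition. It can therefore be repeated any number of times. Kaneko [K] has iterated Cauchy–Schwarz and Poisson summation in a finite field setting.

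Theorem 1 needs a second idea, a folding of Farey arcs. It is related to the methods of Bombieri–Iwaniec [BI] and Jutila [J].

The savings are effective but very small. We do not reach Ivić's conjectured bound $T^{3/4+\varepsilon}$. Nor do we lower the exponent $1/2$ in the error term for $\sum_{n\le x}d_4(n)$.

## 2. Notation and stationary phase

We write $e(t)=e^{2\pi it}$ and $\hat w(\xi)=\int w(t)e(-t\xi)\,dt$. The notation $m\sim M$ means $M<m\le2M$. Fix a smooth $V_0\ge0$, supported in $[\frac12,2]$, with $\sum_{j\in\mathbb Z}V_0(u/2^j)=1$ for $u>0$. Then $\int V_0(u)\,du/u=\log2$.

We use the following standard facts [H, §7.7].

**Lemma 5.** *Let $z$ range over an open subset of $\mathbb R^d$, and $y$ over a bounded open interval. Let $H(z,y)$ be real, with each derivative bounded. Let $a(z,y)$ vanish for $y$ outside a fixed compact subinterval, and have derivatives of order $j$ that are $O_j(R^j)$, where $1\le R\le\lambda^{1/3}$. Fix $A>0$ and put $I(z)=\int a\,e(\lambda H)\,dy$.*

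*(i) If $|H_y|\gg1$ on the support of $a$, then $I(z)\ll\lambda^{-A}$.*

*(ii) If $|H_{yy}|\gg1$ throughout, and $y_*(z)$ denotes the zero of $H_y(z,\cdot)$, then*
$$I(z)=\lambda^{-1/2}b(z)\,e\big(\lambda H(z,y_*(z))\big)+O(\lambda^{-A}).$$
*The derivatives of $b$ of order $j$ are $O_j(R^j)$. Also $b(z)=0$ unless $y_*(z)$ exists and $(z,y_*(z))\in\operatorname{supp}a$.*

Here $b$ is a truncation of the usual asymptotic expansion.

## 3. Proof of Theorem 4

Let $\phi(x,y)$ be smooth and real, with $\phi_{xy}\ne0$. Put $\xi=\phi_x(x,y)$, regard $y$ locally as a function of $(x,\xi)$, and define
$$Y_j=\frac{\partial^jy}{\partial\xi^j}=\big(\phi_{xy}^{-1}\partial_y\big)^jy.$$
Thus $Y_1=1/\phi_{xy}$ and $Y_2=-\phi_{xyy}/\phi_{xy}^3$.

Call a family of pairs $(\phi,w)$ *$\ell$-admissible* if the following hold for some $r>0$:

- Each $w$ is smooth and supported in $[-1/r,1/r]^2$.
- Each $\phi$ is real and smooth on the $r$-neighbourhood of $\operatorname{supp}w$.
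- On that neighbourhood, each derivative of $\phi$ and $w$ is bounded uniformly over the family, and $|\phi_{xy}|,|Y_1|,\dots,|Y_\ell|\ge r$.

**Proposition 6.** *Let $(\phi,w)$ belong to an $\ell$-admissible family. Let $m_0,n_0\in\mathbb R$, $M,N>0$ and $P\ge1$, and suppose that*
$$M,N\le F/P,\qquad F\ge P^{1/2},\qquad N\le P^{\ell/2}.$$
*Define a matrix indexed by $m,n\in\mathbb Z$ by*
$$\mathsf K(m,n)=w(x,y)\,e(F\phi(x,y)),\qquad x=\frac{m-m_0}M,\quad y=\frac{n-n_0}N.$$
*Its operator norm satisfies $\|\mathsf K\|^2\ll FP^{-2^{-\ell}}$. The implied constant depends only on $\ell$ and the family.*

To deduce Theorem 4, assume by symmetry that $1/\beta$ is not a positive integer. For $\phi=x^\alpha y^\beta$ we have $y=c(x)|\xi|^{1/\beta}$, so no $Y_j$ vanishes. Take $w\in C_c^\infty((0,\infty)^2)$ equal to $1$ on $[1,2]^2$, and take $P=F^\eta$ and $\ell=\lceil2/\eta\rceil$.

*Proof of Proposition 6.* Trivially $\|\mathsf K\|^2\ll(M+1)(N+1)$. This is $\ll FP^{-1/2}$ if $N\le P^{1/2}$, which settles $\ell=1$. It is also $\ll F$ if $P$ is bounded.

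So let $\ell\ge2$, assume the result for $\ell-1$, and suppose that $P$ is large and $N>P^{1/2}$. Decrease $r$, apply a partition of unity and translate. We may then assume that $w$ is supported in $[-r,r]^2$ and that the admissibility bounds hold on $[-3r,3r]^2$. On this square $\phi_{xy}$ and $\phi_{xyy}$ have constant signs and size $\asymp1$. Hence
$$g(x,x',y)=\int_0^1\phi_x(x+t(x'-x),y)\,dt$$
satisfies $1/C\le|g_y|,|g_{yy}|\le C$ for a constant $C$.

**Step 1: subdivision and Poisson summation.** Cut the range of $m$ into intervals $I$ of length $P^{1/2}MN/(3CF)$. Since $F/N\ge P$, there are $O(F/(P^{1/2}N))$ of them. Let $\mathsf K_I$ consist of the rows with $m\in I$. Then
$$\|\mathsf K\|^2\le\sum_I\|\mathsf K_I\mathsf K_I^*\|. \tag{2}$$

For $m,m'\in I$ put $s=F(x'-x)=F(m'-m)/M$, so that
$$|m'-m|\le|s|\le P^{1/2}N/(3C).$$
By Poisson summation in $n$, the $(m',m)$ entry of $\mathsf K_I\mathsf K_I^*$ is $N\sum_ke(-kn_0)I_k$, where
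$$I_k=\int w(x',y)\overline{w(x,y)}\;e\big(s\,g(x,x',y)-kNy\big)\,dy .$$

Unless $k\ne0$ and $1/(2C)\le|s/(kN)|\le2C$, Lemma 5(i) gives $I_k\ll(1+|s|+|k|N)^{-4}$. These terms contribute entries $O(N(1+|m-m'|)^{-2})$, hence a matrix of norm $O(N)$. They include all terms with $k=0$ or $|k|>P^{1/2}$.

The matrices for $k$ and $-k$ are adjoint. It remains to treat $1\le k\le P^{1/2}$.

**Step 2: stationary phase.** For such $k$ put
$$\lambda=kN,\qquad\epsilon=\lambda/F\le P^{-1/2},\qquad M'=\epsilon M,\qquad u=\frac s\lambda=\frac{m'-m}{M'}.$$
Then $x'=x+\epsilon u$, and the phase of $I_k$ is $\lambda H$, where
$$H(x,u,y)=u\,g(x,x+\epsilon u,y)-y.$$
For $1/(2C)\le|u|\le2C$, Lemma 5(ii) gives
$$I_k=\lambda^{-1/2}b(x,u)\,e(\lambda\Psi(x,u))+O(\lambda^{-3}),\qquad\Psi(x,u)=H(x,u,y_*).$$
At the critical point $ug_y=1$. So $b$ is supported in $1/C\le|u|\le C$, and it extends smoothly by zero.

The error terms occupy a band $|m-m'|\ll M'\le\lambda$, so they form a matrix of norm $O(\lambda^{-2})$. Put $\mathsf K_k(m,m')=b(x,u)e(\lambda\Psi(x,u))$ for all integers $m,m'$. We have shown that
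$$\|\mathsf K_I\mathsf K_I^*\|\ll N+N\sum_{1\le k\le P^{1/2}}(kN)^{-1/2}\|\mathsf K_k\|. \tag{3}$$

**Step 3: rescaling.** Take a smooth $\rho$ supported in $[-1,1]$ with $\sum_j\rho(X-j)=1$. For $j\in\mathbb Z$ use the coordinates
$$m=m_0+M'(j+X),\qquad m'=m_0+M'(j+X').$$
Then $\mathsf K_k=\sum_j\mathsf K_{k,j}$, where $\mathsf K_{k,j}$ has entries $\tilde w(X,X')e(\lambda\tilde\phi(X,X'))$ with
$$\tilde w=\rho(X)\,b(\epsilon j+\epsilon X,X'-X),\qquad\tilde\phi=\Psi(\epsilon j+\epsilon X,X'-X).$$
Each row and each column meets $O(1)$ of these blocks. Hence $\|\mathsf K_k\|\ll\max_j\|\mathsf K_{k,j}\|$.

We claim that the pairs $(\tilde\phi,\tilde w)$ form an $(\ell-1)$-admissible family. On $\operatorname{supp}\tilde w$ we have $|x|,|y_*|\le r$ and $|H_{yy}|\gg1$. By the implicit function theorem, $\tilde\phi$ is defined and has bounded derivatives on a neighbourhood of fixed radius.

Put $x_1=\epsilon j$. As a function of $(X,X',y)$,
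$$H=u\,\phi_x(x_1,y)-y+O(\epsilon),\qquad u=X'-X,$$
in every $C^i$ norm. Let $y_0(u)$ be the critical point of $y\mapsto u\phi_x(x_1,y)-y$, and $\Psi_0(u)$ the critical value. Then $\tilde\phi=\Psi_0(X'-X)+O(\epsilon)$ in every $C^i$ norm.

The critical point equation and differentiation of $\Psi_0$ give
$$u=Y_1(x_1,y_0),\qquad\Psi_0'(u)=\phi_x(x_1,y_0)=\xi .$$
So for the phase $\Psi_0(X'-X)$, the new frequency variable is $\tilde\xi=\partial_X\Psi_0(X'-X)=-\xi$, and $X'=X+Y_1$. Differentiating $i$ times in $\tilde\xi$ gives $(-1)^iY_{i+1}$. The quantities attached to $\tilde\phi$ therefore satisfy
$$\tilde Y_i=(-1)^iY_{i+1}(x_1,y_0)+O(\epsilon)\qquad(1\le i\le\ell-1).$$
As $P$ is large, these have size $\asymp1$, and so does $\tilde\phi_{XX'}=1/\tilde Y_1$. This proves the claim.

**Step 4: induction.** The parameters $(M',M',\lambda)$ satisfy
$$M'=\lambda M/F\le\lambda/P,\qquad\lambda\ge N>P^{1/2},\qquad M'\le NP^{-1/2}\le P^{(\ell-1)/2}.$$
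The induction hypothesis gives $\|\mathsf K_k\|\ll\lambda^{1/2}P^{-2^{-\ell}}$. By (2) and (3),
$$\|\mathsf K\|^2\ll\frac F{P^{1/2}N}\cdot N\big(1+P^{1/2-2^{-\ell}}\big)\ll FP^{-2^{-\ell}}.\qquad\blacksquare$$

## 4. Proof of Theorem 1

### 4.1 Two lemmas

**Lemma 7.** *Let $R,t_0\ge1$. Let $E\subset[0,R]$ be a finite union of intervals, each of length at least $t_0^{-2}$. For $H\in C^1(E)$,*
$$\sum_{1\le t\le t_0}\ \sum_{v:\ v/t\in E}|H(v/t)|\ll R^{1/2}t_0\log(2t_0)\Big(t_0^2\int_E|H|^2+t_0^{-2}\int_E|H'|^2\Big)^{1/2}.$$

*Proof.* Distinct fractions with denominator at most $t_0$ are $t_0^{-2}$-spaced. By the Sobolev inequality on intervals of that length, the sum of $|H|^2$ over those in $E$ is bounded by a constant times the bracket. The pairs with $\gcd(v,t)=j$ give $O(Rt_0^2/j^2)$ distinct fractions. Apply Cauchy–Schwarz for each $j$, and sum over $j$. ∎

We also use the mean value theorem for trigonometric polynomials in the variable $\theta^2$. For $0\le\theta_1<\theta_2$ and $L\ge1$ it gives
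$$\int_{\theta_1}^{\theta_2}\Big|\sum_{m\ge L}c_me(m^2\theta^2/2)\Big|^2\theta\,d\theta\ll\big(\theta_2^2-\theta_1^2+L^{-1}\big)\sum|c_m|^2. \tag{4}$$

**Lemma 8.** *Let $2\le Q\le N^{1/100}$. Let $g(\theta)=(a\theta+b)/(c\theta+d)$ have integer entries $O(Q^3)$ with $ad-bc=1$, and suppose $g$ is not the identity. Let $J$ be an interval on which $\theta$, $g(\theta)$ and $g'(\theta)$ lie in $[1/Q,Q]$. For intervals $I_1,I_2\subset[N/Q,NQ]$, put $G_i(\theta)=\sum_{m\in I_i}e(m^2\theta^2/2)$. Then*
$$\int_JG_1(\theta)\overline{G_2(g(\theta))}\,\theta\,d\theta\ll NQ^{-6}+N^{5/6}Q^{C_0},$$
*where $C_0$ is an absolute constant.*

*Proof.* Put $z=\theta^2$ and $p(z)=g(\theta)^2$, and define $\lambda(z)>0$ by
$$\lambda^2=\frac1{p'(z)}=\frac{\theta(c\theta+d)^3}{a\theta+b}.$$
Primes on $p$ and $\lambda$ denote derivatives in $z$.

We first show that $\lambda''$ does not vanish identically. If it did, $\lambda^2$ would be the square of a polynomial in $\theta$. For $\lambda^2$ to be a polynomial we need $b=0$ or $a=0$. If $b=0$, being a square forces $c=0$, so $g$ is the identity. If $a=0$, it forces $d=0$, so $g(\theta)=-1/\theta<0$. Both cases are excluded.

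Consequently each of $\lambda'/\lambda$ and $\lambda''/\lambda$ is a nonzero integer polynomial in $\theta$, of bounded degree, divided by $(4\theta(a\theta+b)(c\theta+d))^4$. Remove from $J$ the points within $Q^{-20}$ of the real part of a root of either polynomial.

By (4), the integral of $|G_1|^2\theta$ over the removed set is $O(NQ^{-18})$. After a change of variable, (4) also gives $\int_J|G_2(g(\theta))|^2\theta\,d\theta\ll NQ^6$. So the removed set contributes $O(NQ^{-6})$.

On the rest of $J$, each of $\lambda,|\lambda'|,|\lambda''|$ lies between $Q^{-O(1)}$ and $Q^{O(1)}$, and $|\lambda'''|\le Q^{O(1)}$. Cut this set into $Q^{O(1)}$ intervals on which $\lambda,\lambda',\lambda''$ vary by at most a factor $2$. On each we must bound
$$\sum_{m\in I_1}\sum_{n\in I_2}\int_{z_1}^{z_2}e(f(z))\,dz,\qquad f(z)=\tfrac12\big(m^2z-n^2p(z)\big).$$
Here $f'=\frac12(m^2-n^2/\lambda^2)$, $f''=n^2\lambda'/\lambda^3$ and $f'''\ll N^2Q^{O(1)}$.

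By [T, Lemmas 4.2, 4.4 and 4.6], the integral equals
$$\frac{e(f(z_*)\pm\frac18)}{|f''(z_*)|^{1/2}}+O\bigg(Q^{O(1)}\Big(N^{-6/5}+\sum_{i=1,2}\frac{N^{-1}}{1+|n-m\lambda(z_i)|}\Big)\bigg).$$
The main term is present only if some $z_*\in[z_1,z_2]$ has $\lambda(z_*)=n/m$. The errors sum to $O(N^{4/5}Q^{O(1)})$.

Let $\mu=n/m$, and let $z(\mu)$ be the inverse function of $\lambda$. Then $f(z_*)=m^2\psi(\mu)$ with $\psi=\frac12(z-\mu^2p(z))$. Using $p'(z(\mu))=\mu^{-2}$, we find
$$\psi_\mu=-\mu p,\qquad\psi_{\mu\mu}=-p-z_\mu/\mu,\qquad\psi_{\mu\mu\mu}=-z_{\mu\mu}/\mu .$$
Hence
$$\frac{\partial^3}{\partial n^3}f(z_*)=\frac{\lambda''(z_*)}{n\,\lambda'(z_*)^3}.$$
For fixed $m$ this has constant order of magnitude, within a factor $Q^{O(1)}$ of $1/N$. The amplitude $|f''(z_*)|^{-1/2}$ has supremum and total variation $O(N^{-1}Q^{O(1)})$ in $n$.

The third derivative test [T, Theorem 5.11] now bounds the sum over $n$ by $N^{-1/6}Q^{O(1)}$. Summing over $m$ proves the lemma. ∎

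### 4.2 Reduction to a balanced triple sum

Put $N=T^{1/2}$ and $Q=\lfloor T^\kappa\rfloor$. Choose the absolute constant $\kappa>0$ so small that Lemma 8 applies and gives $O(NQ^{-6})$. Then choose $\eta>0$ sufficiently small in terms of $\kappa$.

Write $A\lesssim B$ if $A\ll T^{C\eta}B$ for an absolute constant $C$. A *weight* is a smooth function, supported in a fixed compact subset of $(0,\infty)^d$, whose derivatives of order $j$ are $O_j(T^{Cj\eta})$.

Ivić [I2, (11.9)] proved that
$$\int_T^{2T}Z^3=2\pi\sqrt{\tfrac23}\sum_{(T/2\pi)^{3/2}\le n\le(T/\pi)^{3/2}}\frac{d_3(n)}{n^{1/6}}\cos\big(3\pi n^{2/3}+\tfrac\pi8\big)+O(T^{3/4+\varepsilon}).$$
Average this formula smoothly as its parameter runs over $[T,T+T^{1-\eta}]$. By Hölder's inequality and the fourth moment of $\zeta$, the left side changes by $O(T^{1-\eta/4}\log^3T)$.

On the right, the cutoff becomes a weight $W(n/T^{3/2})$ of bounded variation. The Mellin transform of $u^{-1/6}W(u)$ at $i\tau$ is $O(1/(1+|\tau|))$, and it is negligible for $|\tau|>T^{2\eta}$.

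Open $d_3$, insert dyadic partitions and apply Mellin inversion. This loses only a power of $\log T$. It therefore suffices to prove, for some $\delta>0$, that
$$S:=\sum_{n_1,n_2,n_3}\ \prod_{i=1}^3V_i(n_i/N_i)\cdot e\big(\tfrac32(n_1n_2n_3)^{2/3}\big)\ll T^{5/4-\delta}. \tag{5}$$
Here the $V_i$ are weights, $N_1\le N_2\le N_3$, and $N_1N_2N_3\asymp T^{3/2}$.

If $N_3>T^{9/10}$, the second derivative test in $n_3$ gives
$$S\lesssim N_1N_2(T^{1/2}+N_3T^{-1/2})\ll T^{11/10}.$$

If $T^{1/2+\eta}<N_3\le T^{9/10}$, then $N_1N_2\ll T^{1-\eta}$. Apply Theorem 4 to the variables $n_1n_2$ and $n_3$, with $\alpha=\beta=\frac23$ and $F\asymp T$. The product of the coefficient norms is $O(T^{3/4+\varepsilon})$, so (5) follows.

In the remaining case every $N_i$ is $NT^{O(\eta)}$.

### 4.3 Folding the Farey arcs

Write $m=n_1$ and $n=n_2$. Apply Poisson summation in $n_3$, followed by Lemma 5. The frequencies that matter are $k\asymp K:=T/N_3$. The critical point is $n_3=(mn)^2/k^3$, and the critical value is $m^2n^2/(2k^2)$.

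Put $\theta=n/k$ and $\Theta=N_2/K=T^{O(\eta)}$. The amplitude is $N_3T^{-1/2}$ times a weight in $(m/N_1,\theta/\Theta,k/K)$. Separate these three variables by Mellin inversion. At a cost $T^{O(\eta)}$, we are left with
$$S'=\sum_{n,k\ge1}U_2\Big(\frac{n}{k\Theta}\Big)U_3\Big(\frac kK\Big)G\Big(\frac nk\Big),\qquad G(\theta)=\sum_mU_1\Big(\frac m{N_1}\Big)e(m^2\theta^2/2),$$
where the $U_i$ are weights. We shall show that
$$S'\lesssim N^{5/2}Q^{-1/5}. \tag{6}$$
Since $N^{5/2}=T^{5/4}$ and $\eta$ is small in terms of $\kappa$, this gives (5).

Cover the support of $U_2(\cdot/\Theta)$ by arcs $[a/q,a'/q')$ between consecutive Farey fractions of order $Q$. There are $\lesssim Q^2$ arcs, and each has length between $Q^{-2}$ and $Q^{-1}$. By (4), each arc $J$ satisfies
$$\int_J|G|^2\lesssim N|J|,\qquad\int_J|G'|^2\lesssim N^5|J|. \tag{7}$$

**Bad arcs.** Put $Y=Q^{2/5}$, and call an arc *bad* if $\min(q,q')<Q/Y$. An arc adjacent to a fraction of denominator $q<Q/Y$ has length at most $2/(qQ)$. So the bad arcs have total length $\lesssim1/Y$. By Lemma 7 with $t_0\asymp K$, and by (7), they contribute $\lesssim N^{5/2}Y^{-1/2}$. This is acceptable for (6).

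**Good arcs.** Since $a'q-aq'=1$, the pairs $(n,k)$ with $n/k$ in a given arc are exactly
$$(n,k)=(t-v)(a,q)+v(a',q'),\qquad0\le v<t.$$
With $s=v/t$ we have $k=t\,q_\gamma(s)$ and $n/k=\gamma(s)$, where
$$q_\gamma(s)=q+(q'-q)s,\qquad\gamma(s)=\frac{a+(a'-a)s}{q_\gamma(s)}.$$
Here $\gamma\in SL_2(\mathbb Z)$ and $\gamma'=q_\gamma^{-2}$. The point of these coordinates is that all arcs now share the variables $(v,t)$.

On a good arc $Q/Y\le q_\gamma\le Q$. So we may restrict to $t\le t_0$ for some $t_0\asymp KY/Q$. Having done so, apply Mellin inversion to $U_3$. Up to a negligible error, the good arcs contribute
$$\lesssim\sup_{|\tau|\lesssim1}\ \sum_{0\le v<t\le t_0}|H(v/t)|,$$
where
$$H(s)=\sum_{\gamma\ \mathrm{good}}c_\gamma(s)G(\gamma(s)),\qquad c_\gamma(s)=U_2(\gamma(s)/\Theta)\,q_\gamma(s)^{i\tau}.$$
Each $c_\gamma$ has supremum and total variation $\lesssim1$.

Expand $\int_0^1|H|^2$. In the term indexed by $(\gamma_1,\gamma_2)$, substitute $\theta=\gamma_1(s)$, so that $ds=q_{\gamma_1}^2d\theta$. By (7), the diagonal terms total $\lesssim Q^2N$.

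If $\gamma_1\ne\gamma_2$, then $g=\gamma_2\gamma_1^{-1}$ is not the identity. Its entries are $\lesssim Q^2$, and $Y^{-2}\le g'\le Y^2$ on the arc. Remove the weights by partial summation and partial integration, and apply Lemma 8. Each such term is $\lesssim Q^2\cdot NQ^{-6}$, and there are $\lesssim Q^4$ of them. Therefore
$$\int_0^1|H|^2\lesssim Q^2N.$$

For the derivative, write $G'(\theta)=2\pi i\theta N_1^2\tilde G(\theta)$, where $\tilde G$ has the same form as $G$. The factor $\gamma(s)\gamma'(s)N_1^2$ has supremum and total variation $\lesssim t_0^2$. The same argument therefore bounds the mean square of $\sum c_\gamma\gamma'G'(\gamma)$ by $\lesssim t_0^4Q^2N$. The terms containing $c_\gamma'$ are much smaller by Cauchy–Schwarz, since $c_\gamma'\lesssim Y$. Thus
$$\int_0^1|H'|^2\lesssim t_0^4Q^2N.$$

By Lemma 7, the good arcs contribute
$$\lesssim t_0^2QN^{1/2}\lesssim N^{5/2}Y^2/Q=N^{5/2}Q^{-1/5}.$$
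This proves (6). Summing over dyadic ranges of $T$ proves Theorem 1. ∎

## 5. A level of distribution in short intervals

Theorems 2 and 3 rest on the following estimate.

**Proposition 9.** *For $0<\eta<\frac12$ there is $\delta=\delta(\eta)>0$ with the following property. Fix $w\in C_c^\infty(\mathbb R)$ and $V\in C_c^\infty(0,\infty)$. Suppose that*
$$x^{1/2-\delta}\le h\le x^{1/2},\qquad\tfrac12\le M\le x^{1/2-\eta},\qquad B\ge1,\qquad MB\le x^{1-\eta}.$$
*Then*
$$\sum_{m\sim M}\bigg|\sum_bV\Big(\frac bB\Big)\bigg(\sum_aw\Big(\frac{mab-x}h\Big)-\frac{h\hat w(0)}{mb}\bigg)\bigg|\ll hx^{-\delta}.$$

*Proof.* Poisson summation gives
$$\sum_aw\Big(\frac{qa-x}h\Big)=\frac hq\sum_k\hat w\Big(\frac{kh}q\Big)e\Big(-\frac{kx}q\Big). \tag{8}$$
Take $q=mb$. The term $k=0$ cancels the subtracted main term, and the terms with $|k|>x^\delta MB/h$ are negligible. In the remaining terms write
$$\hat w(kh/q)\,e(-kx/q)=\int w(t)\,e(-k(x+ht)/q)\,dt. \tag{9}$$
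After a dyadic decomposition in $k$ and possibly conjugation, it suffices to bound
$$S=\frac h{MB}\sum_{m\sim M}\Big|\sum_{k\sim K}\sum_bV_1(b/B)\,e\Big(\frac{kx'}{mb}\Big)\Big|.$$
Here $V_1\in C_c^\infty(0,\infty)$ is fixed, $x'=x+O(h)$, and $\frac12\le K\le x^\delta MB/h$. The phase has size $F=Kx/(MB)$, and $x^\eta\ll F\le x^{1/2+2\delta}$.

Apply Poisson summation in $b$ and Lemma 5. Up to a negligible error, the sum over $b$ equals
$$BF^{-1/2}\sum_{l\asymp F/B}U(k/K,\,lB/F,\,m/M)\;e\big(2\sqrt{x'kl/m}\big),$$
where $U$ has bounded derivatives. Separate the variables of $U$ by Mellin inversion, and put $n=kl$. Then
$$n\asymp N:=KF/B=F^2M/x\le Fx^{2\delta-\eta}.$$
The coefficient of $m$ is $O(1)$, and that of $n$ is $O(d(n))$.

Let $\mathcal N$ be the operator norm of the matrix $e(2\sqrt{x'n/m})$ on these ranges. Its phase again has size $F$. We obtain
$$S\ll\frac hMF^{-1/2}(MN)^{1/2}x^\varepsilon\mathcal N=hF^{1/2}x^{-1/2+\varepsilon}\mathcal N .$$

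Assume $\delta\le\eta/4$. If $F\le x^{1/2-\eta/2}$, then (1) gives $\mathcal N^2\ll F+M$. Hence $S\ll hx^{-\eta/2+\varepsilon}$.

If $F>x^{1/2-\eta/2}$, then $M,N\le Fx^{-\eta/2}$. Theorem 4 applies with $(\alpha,\beta)=(-\frac12,\frac12)$. It gives $\mathcal N\ll F^{1/2-\delta_1}$ for some $\delta_1=\delta_1(\eta)>0$. Hence $S\ll hx^{2\delta-\delta_1/4+\varepsilon}$.

Taking $\delta=\min(\eta/4,\delta_1/16)$ completes the proof. ∎

## 6. Proof of Theorem 2

By subdividing the interval we may assume $h\le x^{1/2}$. Fix a small $\eta>0$ and take $\delta=\delta(\eta)$ from Proposition 9. Since $d_4\ge0$, it suffices to prove
$$\sum_nd_4(n)\,w\Big(\frac{n-x}h\Big)=\Big(\frac{\hat w(0)}6+O(\eta)+o(1)\Big)h\log^3x \tag{10}$$
for each fixed smooth $w$ supported in $[-1,2]$ with $0\le w\le1$. The constant in $O(\eta)$ will be absolute.

Put $M_0=x^{1/2-\eta}$. For $n$ near $x$,
$$d_4(n)=2\sum_{\substack{mr=n\\m\le M_0}}d(m)d(r)+\rho(n),\qquad\rho(n)=\sum_{\substack{mr=n\\m,r>M_0}}d(m)d(r).$$

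**The main part.** Let $m\sim M$ and $mr=x+O(h)$, and put $B_0=\sqrt{x/M}$. Pair the divisors of $r$ about $\sqrt r$. With $B$ running over $1,2,4,\dots$, this gives
$$2\sum_{B\le B_0/4}\ \sum_{b\mid r}V_0(b/B)\le d(r)\le2\sum_{B\le4B_0}\ \sum_{b\mid r}V_0(b/B).$$
Proposition 9 applies to both bounds. For each $m$, both give the main term $h\hat w(0)(\log(x/m)+O(1))/m$. So the first part of $d_4$ contributes
$$2h\hat w(0)\sum_{m\le M_0}\frac{d(m)}m\log\frac xm+O(h\log^2x)=2h\hat w(0)\log^3x\int_0^{1/2-\eta}u(1-u)\,du+O(h\log^2x).$$
The integral is $\frac1{12}+O(\eta)$. This gives the main term in (10).

**The balanced part.** In $\rho(n)$ we have $|\log(m/r)|\le L:=3\eta\log x$. Majorizing this condition by the Fejér kernel gives
$$\rho(n)\ll\int_{-1}^1f_{\tau/L}(n)\,d\tau,\qquad f_t(n)=\Big|\sum_{mr=n}d(m)d(r)(m/r)^{it}\Big|.$$
The function $f_t$ is multiplicative, $0\le f_t\le d_4$, and $f_t(p)=4|\cos(t\log p)|$. Shiu's theorem [S] gives, uniformly in $t$,
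$$\sum_{x-h\le n\le x+2h}f_t(n)\ll\frac h{\log x}\exp\Big(\sum_{p\le x}\frac{f_t(p)}p\Big).$$

For $p\le e^{1/|t|}$ use $f_t(p)\le4$. For larger $p$ use $4|\cos v|\le2\sqrt2+\sqrt2\cos2v$. By the prime number theorem,
$$\sum_{e^{1/|t|}<p\le x}\frac{\cos(2t\log p)}p=O(1)\qquad(0<|t|\le1).$$
Shiu's bound is therefore $\ll h(\log x)^3(1+|t|\log x)^{2\sqrt2-4}$.

Since $4-2\sqrt2>1$, integrating over $\tau$ shows that $\rho$ contributes $O(\eta h\log^3x)$. This proves (10). ∎

## 7. Proof of Theorem 3

We follow Chebyshev's method, as in [R] and [BH]. The new input is the Type I estimate (11) below.

Let $h=\sqrt x$. Fix a small $\eta>0$, and a smooth $w\ge0$ supported in $(0,1)$ with $\hat w(0)=1$. For $B=1,2,4,\dots$ write $Q=x/B=x^\theta$, and put
$$A_B(q)=\sum_bV_0\Big(\frac bB\Big)w\Big(\frac{bq-x}h\Big),\qquad E(q)=A_B(q)-\frac hqV_0\Big(\frac Qq\Big).$$
Both are supported in $[Q/2,3Q]$. Put $X=h\log2$. Until the last step, assume $x^{1/2}<Q\le2x^{3/4}$. Below, $\delta>0$ depends only on $\eta$.

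**Type I sums.** Proposition 9 gives
$$\sum_{m\le x^{1/2-\eta}}\Big|\sum_{m\mid q}A_B(q)-\frac Xm\Big|\ll hx^{-\delta},\qquad\sum_{m\le x^{1/2-\eta}}\Big|\sum_{m\mid q}E(q)\Big|\ll hx^{-\delta}. \tag{11}$$
Here we replaced smooth sums of length $\gg x^\eta$ by integrals, with negligible error.

The second bound also holds with $E(q)\log(q/Q)$ in place of $E(q)$. Indeed $\log(q/Q)=-\log(b/B)+O(h/x)$, so we may use $V(u)=-V_0(u)\log u$.

**Type II sums.** Robert and Sargos [RS, Theorem 1] proved the following. For $F>1$ and coefficients $a_{k,n},b_m$ bounded by $1$,
$$\sum_{k\sim K}\sum_{n\sim N}\sum_{m\sim M}a_{k,n}b_m\,e\Big(F\frac{kMN}{Kmn}\Big)\ll(KMN)^{1+\varepsilon}\Big(\Big(\frac F{KNM^2}\Big)^{1/4}+\frac1{(KN)^{1/4}}+\frac1{M^{1/2}}+\frac1{F^{1/2}}\Big).$$
We deduce that, for coefficients $\alpha_m,\beta_n\ll x^{o(1)}$,
$$\sum_{x^{2\theta-1+\eta}\le m\le x^{3/2-2\theta-\eta}}\ \sum_n\alpha_m\beta_nE(mn)\ll hx^{-\delta}. \tag{12}$$

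The range is empty unless $\theta<5/8$. Replace $V_0(b/B)$ by $V_0(Q/q)$, at a total cost $O(x^\varepsilon)$. Apply (8) to the sum over $b$, truncate at $|k|\le x^{\theta-1/2+\varepsilon}$, and use (9). Remove the smooth weight in $mn$ by Mellin inversion.

This leaves $h/Q$ times sums of the above type, with $MN\asymp Q$ and $F\asymp Kx/Q$. The resulting bound increases with $K$, so it is
$$\ll hx^{O(\varepsilon)}\Big(\Big(\frac{x^{2\theta-1}}M\Big)^{1/4}+\Big(\frac M{x^{3/2-2\theta}}\Big)^{1/4}+\Big(\frac{x^{2\theta-1}}M\Big)^{1/2}+x^{\theta-3/4}\Big).$$
This proves (12).

**Sums over primes.** Define $C(\theta)$ by $\sum_pA_B(p)\log p=C(\theta)X$. We need three bounds for large $x$.

*(a) If $\theta\le\frac35-\eta$, then $C(\theta)\le1+o(1)$.*

Apply Vaughan's identity to $\sum\Lambda(q)E(q)$, with both parameters equal to $x^{0.21}$. The Type I sums have $m\le x^{0.42}$, and (11) covers them. After dyadic subdivision, each Type II sum has a variable between $x^{0.21}$ and $O(Q^{1/2})$, and (12) covers it. The prime number theorem then gives $\sum\Lambda(q)A_B(q)\sim X$.

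*(b) Throughout the range, $C(\theta)\le4\theta+O(\eta)$.*

Let $D=x^{1/2-\eta}$. By (11) and the linear sieve upper bound [FrI, Ch. 12],
$$\sum_{q:\ p\mid q\,\Rightarrow\,p\ge D^{1/3}}A_B(q)\le(2+o(1))\frac X{\log D}. \tag{13}$$
Multiplying by $\log(3Q)$ gives (b).

*(c) If $\frac35\le\theta\le\frac58$, then $C(\theta)\le4\theta-\frac{32}5(\frac52-4\theta)+O(\eta)$.*

The sum (13) also counts the products $q=p_1p_2$ with $p_1$ in the range of $m$ in (12). It counts each once, because $x^{1/5}<p_1<p_2$. By (12) and the prime number theorem, these products contribute
$$\frac X{\log x}\bigg(\int_{2\theta-1}^{3/2-2\theta}\frac{du}{u(\theta-u)}+O(\eta)\bigg).$$
Subtract this from (13), multiply by $\log(3Q)$, and use $\theta/(u(\theta-u))\ge4/\theta\ge32/5$.

**Conclusion.** Since $\log n=\sum_{q\mid n}\Lambda(q)$,
$$\sum_B\sum_q\Lambda(q)A_B(q)=h\log x+O(h).$$
We have $\sum_bw((bq-x)/h)=h/q+O(1)$. So proper prime powers contribute $O(h)$, and the terms with $Q\le x^{1/2}$ contribute at most $\frac12h\log x+O(h)$.

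Suppose that no integer in $(x,x+h]$ has a prime factor exceeding $x^{3/4}$. Then no prime contributes when $Q>2x^{3/4}$. The values of $\theta$ are spaced $\log2/\log x$ apart. Dividing by $h\log x$ and using (a)–(c), we get
$$1\le\frac12+\frac1{10}+\int_{3/5}^{3/4}4\theta\,d\theta-\frac{32}5\int_{3/5}^{5/8}\Big(\frac52-4\theta\Big)d\theta+O(\eta).$$
The right side is $0.5+0.1+0.405-0.008+O(\eta)=0.997+O(\eta)$. For small $\eta$ this is a contradiction. ∎
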